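# Every non-static spherically symmetric Euler flow of finite energy breaks down

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the full compressible Euler equations in three space dimensions, Newtonian or relativistic, with a constant non-vacuum state at infinity. We prove that a spherically symmetric Sobolev perturbation of this state, of any size, has a global classical solution if and only if the fluid is initially at rest at uniform pressure. We assume no smallness, sign condition or compact support, and the entropy may vary. The proof includes a cross-characteristic estimate resembling one that Athanasiou and Zhu used to bound the density in one dimension.

## 1. Introduction

### 1.1. The problem and previous results

For one-dimensional isentropic flow, the large-data problem is understood: a classical solution is global exactly when the data contain no compression. This is due to Lax [16] and Chen–Pan–Zhu [5] in the Newtonian case, and to Athanasiou–Zhu [2] in the relativistic case. In particular, every nontrivial localized disturbance of a constant state breaks down.

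In three dimensions dispersion competes with compression, and the question becomes:

> Does every localized acoustic disturbance of a non-vacuum constant state break down, whatever its size and shape?

The known results are of four kinds.

* **Sign or size conditions.** Sideris [20] proved breakdown for compactly supported perturbations satisfying certain integral inequalities. For relativistic fluids with a non-vacuum background, Guo–Tahvildar-Zadeh [12] and Pan–Smoller [19] require large radial momentum. The three-dimensional blow-up theorems of [2] require vacuum.
* **Small data.** Yin [22] and Godin [11] treated small compactly supported spherical perturbations, the latter with variable entropy. Christodoulou [7] and Christodoulou–Miao [8] proved shock formation without symmetry under a compression condition. Klainerman–Wang–Yang–Yu [15] recently removed that condition. Their data are irrotational, isentropic and compactly supported, with amplitude below a threshold that depends on the profile. They conjecture an analogue with vorticity and entropy.
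* **Large radial data.** Cai–Chen–Wang [3] and Chen–El-Katri–Hu–Shen [4] proved breakdown for expanding waves containing sufficiently strong compression.
* **Global solutions.** Yu [23] constructed nontrivial future-global solutions, and Wang [21] constructed global solutions in an exterior region. Abbrescia–Speck–Yu [1] obtained global *spherically symmetric* solutions with finite kinetic energy and a small density tail of order $1/r$.

To my knowledge, the question was open for large data even in the spherically symmetric, isentropic, compactly supported case. We settle it in spherical symmetry, in the whole Sobolev class of the local existence theory.

### 1.2. The result

The unknowns are the pressure $p$, which lies in an open interval $I\subset(0,\infty)$, the velocity $v$, and the entropy $S$. The equation of state is given by a smooth enthalpy per particle $h(p,S)$ on $I\times\mathbb R$. The particle density is $n=1/h_p$. For classical solutions the Euler equations read

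$$
\partial_tN+\operatorname{div}(Nv)=0,\qquad \partial_tM+\operatorname{div}(M\otimes v)+\nabla p=0,\qquad \partial_tS+v\cdot\nabla S=0. \tag{1}
$$

We treat two cases together, and define an auxiliary function $g$ in each.

* *Newtonian:* $N=n$, $M=nv$, and $g=h$.
* *Relativistic:* $|v|<1$, $h>0$, $\Gamma=(1-|v|^2)^{-1/2}$, $N=n\Gamma$, $M=nh\Gamma^2v$, and $g=h^2$.

Write $U=(p,v,S)$ and fix a constant state $\bar U=(\bar p,0,\bar S)$. We use the following conditions.

**(A1)** $g_p>0$ and $g_{pp}<0$. Thus the density and sound speed are positive, and the relativistic sound speed is less than $1$.

**(A2)** $g_{ppp}(\bar p,\bar S)\ne0$. This is genuine nonlinearity at the single state $\bar U$.

**(A3)** $h(p,S)-h(\bar p,S)\le C(1+p)\,h_p(p,S)$ for all $p\in I$, locally uniformly in $S$.

**Theorem 1.** *Assume (A1) and (A2). Let $U\in C^1([0,\infty)\times\mathbb R^3)$ be a spherically symmetric solution of (1) with*
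$$U-\bar U\in C([0,\infty);H^1(\mathbb R^3)).$$
*Suppose either that (A3) holds, or that $p-\bar p$ and $v$ have compact support at $t=0$. Then $v\equiv0$ and $p\equiv\bar p$.*

No bound on the solution as $t\to\infty$ is assumed.

We recall the local theory for symmetrizable hyperbolic systems [17, Chapter 2]. Let $U_0\in\bar U+H^k$, with $k\ge3$ an integer, take values in the state space. There is a unique maximal solution with $U-\bar U\in C([0,T^*);H^k)\cap C^1([0,T^*);H^{k-1})$. If $T^*<\infty$, then its first derivatives are unbounded or it leaves every compact set of states. Uniqueness preserves spherical symmetry. Since $(\bar p,0,S_0)$ is stationary for every $S_0$, Theorem 1 gives a necessary and sufficient condition.

**Corollary 2.** *Assume (A1)–(A3), and let $U_0\in\bar U+H^k(\mathbb R^3)$, $k\ge 3$, be spherically symmetric. Then*
$$T^*=\infty\quad\Longleftrightarrow\quad v_0\equiv0\ \text{ and }\ p_0\equiv\bar p .$$
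*If $p_0-\bar p$ and $v_0$ have compact support, (A3) is not needed.*

**Examples.** Put $h_\gamma=\frac{\gamma}{\gamma-1}e^{S/\gamma}p^{1-1/\gamma}$. Conditions (A1)–(A3) hold for the Newtonian polytropic gas $h=h_\gamma$ with $\gamma>1$. They also hold for the relativistic ideal gas $h=1+h_\gamma$ with $1<\gamma\le2$.

For a relativistic barotropic fluid with mass-energy density $\varrho(p)$, we have $h/h_p=\varrho+p$ and
$$
g_{pp}=\frac{2h^2(1-\varrho_p)}{(\varrho+p)^2},\qquad g_{ppp}=\frac{2h^2\,[\,2\varrho_p(\varrho_p-1)-(\varrho+p)\varrho_{pp}\,]}{(\varrho+p)^3}.
$$
So (A1)–(A3) hold for the laws $p=\text{const}\cdot\varrho^\gamma$, $\gamma\ge1$, of [2], on the range where the sound speed is less than $1$. The Newtonian isothermal gas satisfies only (A1) and (A2), so it is covered for compactly supported data.

**Sharpness and scope.**

* The decay assumption cannot be weakened to $U-\bar U=O(1/r)$, by [1].
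* Condition (A2) cannot be dropped. When it fails, isentropic potential flow satisfies the null condition, and small compactly supported data give global solutions [6, 14].
* Symmetry cannot simply be dropped, because there are localized steady flows with vorticity [10].

We do not treat large irrotational data without symmetry, and we do not determine the time or type of the singularity. Large radial solutions can implode [18] as well as form shocks.

### 1.3. The method

Athanasiou and Zhu must control the difference of the two Riemann invariants, which is constant along neither characteristic family. They differentiate it along one family. The result is a multiple of a weighted gradient that they can bound along the *other* family.

A similar structure holds for a weighted velocity potential $\psi$. Far from the centre, up to controlled errors,
$$\partial_-\psi=Y_+,\qquad \partial_+Y_+=0,$$
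where $\partial_+$ and $\partial_-$ are the outgoing and incoming characteristic derivatives. Thus information at infinity bounds $Y_+$, and integration along the opposite family bounds $\psi$.

The information at infinity comes from one more observation. A nonzero outgoing wave either compresses or rarefies. Compression makes characteristics cross. Rarefaction spreads the wave over a width of order $\log r$ at fixed weighted amplitude, which requires unbounded energy. So a global solution does not radiate (Section 4). The cross-characteristic estimate then leads to the conclusion that its energy is zero (Sections 5–7).

The logarithmic drift of characteristics is classical; see John [13]. The virial identity in Section 6 is of the type used in [20] and [2, Section 6]. The strategy of showing that non-radiating solutions are stationary is familiar from Duyckaerts–Kenig–Merle [9].

## 2. Lagrangian form and energy

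Let $U$ be as in Theorem 1, and let $u$ be its radial velocity. Constants may depend on the solution but not on $t$, unless stated otherwise.

Radial $H^1$ functions satisfy $r^2f(r)^2\le\int_r^\infty(f^2+f'^2)s^2\,ds$. Since $U-\bar U$ maps compact time intervals to compact subsets of $H^1$,

$$
r\,|U-\bar U|\to0\quad\text{as } r\to\infty,\ \text{uniformly on bounded time intervals.} \tag{2}
$$

Also $u(t,0)=0$. So the particle flow exists for all time and consists of $C^1$ diffeomorphisms of $[0,\infty)$.

Put $V(S)=h_p(\bar p,S)$. Label the particle initially at radius $r_0$ by $x$, where
$$x^3=3\int_0^{r_0}N(0,s)\,V(S(0,s))\,s^2\,ds .$$
Then $dx/dr_0$ is bounded above and below by positive constants, and $x/r_0\to1$ at infinity. Let $r(t,x)$ be the radius of this particle at time $t$. Then $r/x\to1$ as $x\to\infty$, uniformly on bounded time intervals.

From now on the independent variables are $(t,x)$. The entropy is a bounded $C^1$ function $S(x)$, and

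$$
xS'\in L^2(0,\infty),\qquad S'\in L^1(0,\infty),\qquad |S(x)-\bar S|\le C/x. \tag{3}
$$

Set $q=p-\bar p$. Let $G=h-u^2/2$ in the Newtonian case and $G=h/\Gamma$ in the relativistic case. In both cases $G_p=1/N$, and $-G_u$ is the radial component of $M/N$. Define
$$
L(q,u,S)=q+\frac{h(\bar p,S)-G(\bar p+q,u,S)}{V(S)},\qquad J=1-L_q=\frac1{NV}>0 .
$$
Conservation of particles gives $r^2r_x=x^2J$. Since $r_t=u$, the first two equations in (1) become

$$
x^2\partial_tL_q+\partial_x(r^2u)=0,\qquad x^2\partial_tL_u+r^2q_x=0. \tag{4}
$$

In the two cases respectively,
$$
V\,(L_{qq},L_{qu},L_{uu})=(-h_{pp},\,0,\,1),\qquad V\,(L_{qq},L_{qu},L_{uu})=(-h_{pp}/\Gamma,\ h_pu\Gamma,\ h\Gamma^3).
$$
In the relativistic case (A1) gives $-hh_{pp}>h_p^2$. Hence in both cases $L$ has positive definite Hessian in $(q,u)$ on its convex domain. Both $L$ and $\nabla L=(L_q,L_u)$ vanish at $(q,u)=0$.

Define the relative energy by
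$$\eta=qL_q+uL_u-L,\qquad \mathcal E(t,x)=\int_0^x\eta(t,s)\,s^2\,ds .$$
By strict convexity, $\eta\ge0$, with equality only when $q=u=0$. Near that state $\eta$ is comparable to $q^2+u^2$. Thus $E:=\mathcal E(0,\infty)$ is finite.

By (4), $\partial_t(x^2\eta)+\partial_x(r^2qu)=0$. Together with (2), this gives

$$
\partial_t\mathcal E=-r^2qu,\qquad 0\le\mathcal E(t,x)\le\mathcal E(t,\infty)=E. \tag{5}
$$

**It therefore suffices to prove that $E=0$.**

For small $\xi\in\mathbb R^2$, convexity gives $\xi\cdot\nabla L\le\eta+L(\xi,S)\le\eta+C|\xi|^2$. Take $\xi$ parallel to $\nabla L$, with length the minimum of $\sqrt\eta$ and a small fixed constant. We obtain

$$
|L_q|+|L_u|\le C(\eta+\sqrt\eta) \tag{6}
$$

for all $(q,u)$, however large. Since $r^3-x^3=-3\int_0^xL_q\,s^2ds$, (5), (6) and the Cauchy–Schwarz inequality give $|r^3-x^3|\le Cx^{3/2}$ for $x\ge1$. Hence

$$
|r(t,x)-x|\le Cx^{-1/2}\qquad(t\ge0,\ x\ge1). \tag{7}
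$$

## 3. Riemann invariants and weighted gradients

For $x>0$ put
$$
b=\frac{x^2}{r^2},\qquad \Lambda_\pm=L_{qu}\pm\sqrt{L_{qq}L_{uu}},\qquad \partial_\pm=\partial_x+b\Lambda_\pm\partial_t .
$$
Convexity gives $\Lambda_-<0<\Lambda_+$. The integral curves of $\partial_+$ and $\partial_-$ are the *outgoing* and *incoming* characteristics. These vector fields are $C^1$, so distinct characteristics of one family do not meet. By (2), their speeds $dx/dt$ are bounded on $[0,T]\times[1,\infty)$ for each $T$.

The Riemann invariants are $w_\pm=\theta(u)\pm\ell(q,S)$, where $\ell(0,S)=0$ and, in the two cases respectively,
$$
\theta=u,\quad \ell_q=\sqrt{-h_{pp}}\,;\qquad\qquad \theta=\operatorname{artanh}u,\quad \ell_q=\sqrt{-h_{pp}/h}.
$$
In both cases $\ell_q/\theta'=\sqrt{L_{qq}/L_{uu}}$. Equations (4) read
$$
u_x+b(L_{qq}q_t+L_{qu}u_t)=-2u\,\frac{r_x}r,\qquad q_x+b(L_{qu}q_t+L_{uu}u_t)=0 .
$$
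Multiply the first by $\theta'$ and the second by $\pm\ell_q$, and add. This gives

$$
\partial_\pm w_\pm=-2u\,\theta'(u)\,\frac{r_x}{r}\pm\ell_S\,S'. \tag{8}
$$

Write $|w|=\max(|w_+|,|w_-|)$. The functions $\theta$ and $\ell(\cdot,S)$ are strictly increasing, and $S$ is bounded. So when $|w|$ is small, $(q,u)$ is a smooth function of $(w_+,w_-,S)$, and $|q|+|u|+|\ell_S|\le C|w|$.

Regard $\Lambda_+$ as a function of $(w_+,w_-,S)$. Define constants by evaluating at $\bar U$:
$$\beta=L_{uu},\qquad \nu=\sqrt{L_{qq}L_{uu}},\qquad \kappa=-\partial\Lambda_+/\partial w_+ .$$
Thus $\ell_q=\nu/\beta$ at $\bar U$.

Condition (A2) says that **$\kappa\neq0$**. Indeed, $V\Lambda_+$ equals $\sqrt{-h_{pp}}$ or $\Gamma(h_pu+\sqrt{-hh_{pp}})$. Along the curve $w_-=0$, $S=\bar S$, we have $du=\ell_q\,dq$ and $dw_+=2\ell_q\,dq$ at $\bar U$. The derivative of $V\Lambda_+$ with respect to $q$ along this curve is, at $\bar U$,
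$$-\frac{g_{ppp}}{2\sqrt{-h_{pp}}}\qquad\text{or}\qquad-\frac{g_{ppp}}{4\sqrt{-hh_{pp}}}.$$

Fix a large $X_0$. By (7), $b=1+O(x^{-3/2})$ for $x\ge X_0$. In this region define the potential
$$\phi(t,x)=-\frac1\beta\int_x^\infty bL_u\,ds .$$
By (5), (6) and the Cauchy–Schwarz inequality, the integral converges uniformly in $t$, and

$$
|\phi(t,x)|\le Cx^{-1/2}. \tag{9}
$$

By (4), $\partial_t(bL_u)=-q_x-2ubL_u/r$. Differentiate the integral over a finite interval and pass to the limit using (2). This shows that $\phi$ is $C^1$, with

$$
\beta\phi_x=bL_u,\qquad \beta\phi_t=-q+2\int_x^\infty\frac{u\,bL_u}{r}\,ds. \tag{10}
$$

Our weighted quantities are
$$W_\pm=xw_\pm,\qquad \psi=x\phi,\qquad Y_\pm=W_\pm+\phi .$$
To measure errors, put $|W|=x|w|$ and
$$
m(t,x)=|W(t,x)|+x\int_x^\infty\frac{|W(t,s)|}{s^2}\,ds,\qquad \omega=x^{-2}+|S'|,\qquad \Omega(x)=\int_x^\infty\omega\,ds .
$$
By (3), $x\omega\in L^2(1,\infty)$. The Cauchy–Schwarz inequality and Hardy's inequality $\|\int_x^\infty f\|_{L^2}\le2\|xf\|_{L^2}$ give, for $x\geq 1$,

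$$
x^{-1}\le\Omega(x)\le Cx^{-1/2},\qquad \Omega\in L^2(1,\infty). \tag{11}
$$

Call a point $(t,x)$ **quiet** if $x\ge X_0$ and $|W(t,s)|\le1$ for all $s\ge x$. At a quiet point $m\le2$.

**Lemma 3.** *If $X_0$ is large enough, then at every quiet point $\nu/2\le\pm b\Lambda_\pm\le2\nu$, and*

$$
u=\tfrac12(w_++w_-)+O(m/x^2),\qquad \tfrac\nu\beta\, q=\tfrac12(w_+-w_-)+O(m/x^2), \tag{12}
$$

$$
|\partial_\pm Y_\pm|\le C\omega m,\qquad \partial_-\psi=Y_++O(m/x), \tag{13}
$$

$$
\psi_x=\tfrac12(Y_++Y_-)+O(m/x),\qquad \nu\psi_t=\tfrac12(Y_--Y_+)+O(m/x). \tag{14}
$$

*Moreover, there is a constant $C_0$ such that, on any arc of a $\pm$ characteristic consisting of quiet points with $x\ge x_*$,*

$$
\operatorname{osc}W_\pm\le C_0\,x_*^{-1/2}. \tag{15}
$$

*Proof.* At a quiet point $|w|\le\min(1,m)/x$. By (3), (7) and $r_x=bJ$, each of
$$S-\bar S,\qquad b-1,\qquad xr_x/r-1,\qquad b\Lambda_\pm\mp\nu$$
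is $O(1/x)$. This gives the bound on the slopes, and Taylor's formula gives (12).

The integral in (10) is bounded by $C\int_x^\infty|W|^2s^{-3}ds\le Cm/x^2$. Therefore
$$\phi_x=\tfrac12(w_++w_-)+O(m/x^2),\qquad \nu\phi_t=\tfrac12(w_--w_+)+O(m/x^2),$$
and so $\partial_\pm\phi=w_\mp+O(m/x^2)$. These formulas give (14) and the second part of (13).

By (8) and (12),
$$\partial_\pm W_\pm=w_\pm-(w_++w_-)+O(\omega m)=-w_\mp+O(\omega m).$$
Adding $\partial_\pm\phi$ gives the first part of (13). Integrating that bound and using (9) and (11) gives (15). ∎

## 4. A global solution does not radiate

By (2), we can fix $X\ge X_0$ such that
$$C_0X^{-1/2}\le\tfrac18,\qquad |W(0,x)|\le\tfrac18\quad\text{for }x\ge X .$$
In the compactly supported case we also require $q(0,x)=u(0,x)=0$ for $x\ge X$. Let $Q=[0,\infty)\times[X,\infty)$.

**Proposition 4.** *Every point of $Q$ is quiet, and $|W_+|\le C_0x^{-1/2}$ on $Q$.*

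*Proof.* Let $T>0$ be such that

$$
|W_+(t,X)|\le\tfrac14\qquad\text{for }0\le t\le T. \tag{16}
$$

Put $\chi(t)=X$ for $t\le T$. For $t\ge T$, let $x=\chi(t)$ be the outgoing characteristic from $(T,X)$. Set
$$Q_T=\{t\ge0,\ x\ge\chi(t)\},\qquad \Sigma=\big([0,T]\times\{X\}\big)\cup\big(\{0\}\times[X,\infty)\big).$$

*Step 1: every point of $Q_T$ is quiet.* The function $t\mapsto\sup_{x\ge\chi(t)}|W(t,x)|$ is continuous by (2), and it is at most $1/8$ at $t=0$. Suppose it is at most $1$ on $[0,t_1]$. Take $(t,x)\in Q_T$ with $t\le t_1$.

The incoming characteristic through this point, followed backward in time, stays in $Q_T$ and reaches $t=0$. By (15),

$$
|W_-(t,x)|\le\sup_{s\ge x}|W(0,s)|+C_0x^{-1/2}\le\tfrac14. \tag{17}
$$

The backward outgoing characteristic cannot cross the characteristic part of $\chi$. So it stays in $Q_T$ until it reaches $\Sigma$. By (15) and (16), $|W_+(t,x)|\le3/8$.

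This improves the assumed bound. By continuity, all of $Q_T$ is quiet, and (17) holds there. In particular, $W_-\to0$ as $x\to\infty$, uniformly in $Q_T$.

*Step 2: the radiation field.* For $a\in\Sigma$, the forward outgoing characteristic from $a$ stays in $Q_T$. By the slope bound, it is a graph $t=\tau_a(x)$ extending to $x=\infty$. By (15), the limit
$$F(a)=\lim_{x\to\infty}W_+(\tau_a(x),x)$$
exists, and

$$
|W_+(\tau_a(x),x)-F(a)|\le C_0x^{-1/2}. \tag{18}
$$

As a locally uniform limit of continuous functions, $F$ is continuous on the curve $\Sigma$. By (2) and (18), $F(a)\to0$ as $a\to\infty$ along $\Sigma$.

*Step 3: $F$ vanishes.* Suppose $F(a_1)=f_0\ne0$. Move from $a_1$ towards infinity along $\Sigma$, and let $a_2$ be the first point where $F=f_0/2$. Then $|F|\ge|f_0|/2$ on the compact arc from $a_1$ to $a_2$.

At quiet points, Taylor's formula gives
$$b\Lambda_+=\Lambda_+(0,0,S(x))-\kappa w_++O\big(|w_-|+x^{-3/2}\big).$$
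With (17) and (18), this yields
$$\tau_a'(x)=\Lambda_+(0,0,S(x))-\frac{\kappa F(a)+o(1)}{x}.$$
The first term does not depend on $a$. Hence

$$
|\tau_{a_1}(x)-\tau_{a_2}(x)|=\big(\tfrac12|\kappa f_0|+o(1)\big)\log x\longrightarrow\infty. \tag{19}
$$

Let $x$ be large. By the intermediate value theorem, every $t$ between $\tau_{a_1}(x)$ and $\tau_{a_2}(x)$ equals $\tau_a(x)$ for some $a$ in the arc. At such points, (12), (17) and (18) give
$$r^2qu=\frac\beta{4\nu}\big(W_+^2-W_-^2\big)+O(1/x)\ \ge\ \frac{\beta f_0^2}{32\nu}.$$
Integrate in $t$ at fixed $x$ and use (5):
$$E\ \ge\ \frac{\beta f_0^2}{32\nu}\,|\tau_{a_1}(x)-\tau_{a_2}(x)| .$$
This contradicts (19). So $F\equiv0$.

*Step 4: continuation in $T$.* By (18), $|W_+|\le C_0x^{-1/2}\le1/8$ on $Q_T$. This improves (16). Since (16) holds for small $T$, it holds for all $T$ by continuity. The sets $Q_T$ exhaust $Q$. ∎

## 5. The cross-characteristic estimate

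The bound $x^{-1/2}$ just fails to be square integrable. A device resembling that of [2] improves it.

**Proposition 5.** *There is a function $\mathcal H\in L^2(X,\infty)$ such that $|W_+(t,x)|\le\mathcal H(x)$ on $Q$.*

*Proof.* By Proposition 4 and (9), $Y_+\to0$ along every outgoing characteristic. Integrating the first part of (13) from infinity gives $|Y_+|\le C\Omega$ on $Q$. The second part of (13) and (11) then give $|\partial_-\psi|\le C\Omega$.

Follow the incoming characteristic from $(t,x)$ forward in time until it meets the line $x=X$. There $\psi$ is bounded, by (9). Thus $|\psi(t,x)|\le C+C\int_X^x\Omega\,ds$. Since $W_+=Y_+-\psi/x$,
$$|W_+(t,x)|\le\mathcal H(x):=C\Big(\Omega(x)+\frac1x\int_X^x\Omega\,ds\Big).$$
This function is in $L^2$, by (11) and Hardy's inequality $\|x^{-1}\int_0^xf\|_{L^2}\le2\|f\|_{L^2}$. ∎

The same identities give decay in time.

**Proposition 6.** *There is $X_1\ge X$ such that $W(t,x)\to0$ as $t\to\infty$ for every $x\ge X_1$. In the compactly supported case, $W(t,x)=0$ for all $t\geq 0$ and $x\ge X_1$.*

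*Proof.* Write $[f](x)=\limsup_{t\to\infty}|f(t,x)|$, and set
$$\mu(x)=\sup_{s\ge x}\,[W](s),\qquad z(x)=\frac{\mu(x)}x+\int_x^\infty\omega\mu\,ds .$$
The function $\mu$ is nonincreasing and at most $1$. We pass upper limits under integrals by the reverse Fatou lemma. This is justified because $W$, $m$ and $\psi_x$ are bounded on $Q$ and $\omega$ is integrable. In particular $[m]\le2\mu$. The constants $C,C_1,C_2$ below do not depend on $X_1$.

*Step 1: bounds on the weighted gradients.* Integrate $|\partial_+Y_+|\le C\omega m$ from $(t,x)$ to infinity, where $Y_+$ vanishes. Integrate $|\partial_-Y_-|\le C\omega m$ backward from $(t,x)$ to the initial line. The foot of the second characteristic tends to infinity with $t$, and $Y_-(0,s)\to0$ as $s\to\infty$. On both characteristics, the time at a fixed label $s$ is at least $t-2\nu s$. Letting $t\to\infty$ and using (14), we obtain

$$
[Y_\pm](x)\le C\int_x^\infty\omega\mu\,ds,\qquad [\psi_x]+[\psi_t]\le Cz. \tag{20}
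$$

*Step 2: $x\mu(x)$ is bounded.* Let $x\ge X_1$. Since $1/s\le s\omega(s)$, Fubini's theorem gives
$$\int_{X_1}^xz\,ds\le2\int_{X_1}^\infty\min(s,x)\,\omega\mu\,ds .$$
Use $W_\pm=Y_\pm-\psi/x$, integrate $\psi_x$ from $X_1$, and apply (9) and (20). We get
$$
[W](x)\le\frac{CX_1^{1/2}}x+\mathcal T\mu(x),\qquad \mathcal Tf(x):=C_1\int_{X_1}^\infty\min(1,s/x)\,\omega(s) f(s)\,ds .
$$
The right side is nonincreasing in $x$, so it also bounds $\mu(x)$.

Choose $X_1$ so that $C_1\Omega(X_1)\le1/2$. The positive operator $\mathcal T$ then satisfies $\mathcal T1\le1/2$ and $\mathcal T(1/s)\le1/(2x)$. Iterating the inequality gives $\mu(x)\le2CX_1^{1/2}/x$. Thus
$$B:=\sup_{x\ge X_1}x\mu(x)<\infty .$$
From the definition of $z$ and (11),

$$
xz(x)+\int_x^\infty z\,ds\le4B\,\Omega(x)\qquad(x\ge X_1). \tag{21}
$$

*Step 3: $B=0$.* Here we must exclude a persistent source flow $u\approx\text{const}/x^2$. By (12),
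$$x^2u=\tfrac x2(Y_++Y_-)-\psi+O(m).$$
Fix $x'>x\ge X_1$. By (20) and (21),

$$
\limsup_{t\to\infty}\Big(|\psi(t,x)-\psi(t,x')|+|x^2u(t,x)+\psi(t,x')|\Big)\le CB\,\Omega(x), \tag{22}
$$

with $C$ independent of $x$ and $x'$.

Now average over a time interval $[t,t+\Delta]$. Since $u=r_t$, (7) shows that the average of $x^2u(\cdot,x)$ is $O(x^{3/2}/\Delta)$. The average of $\psi(\cdot,x')$ differs from $\psi(t,x')$ by at most $\Delta\sup_{[t,t+\Delta]}|\psi_t(\cdot,x')|$. So (20) and (22) imply
$$[\psi](x)\le CB\,\Omega(x)+\frac{Cx^{3/2}}\Delta+C\Delta\,z(x').$$
Let $x'\to\infty$, and then let $\Delta\to\infty$. This gives $[\psi](x)\le CB\,\Omega(x)$.

Together with (20) and (21), we obtain $[W](x)\le C_2B\,\Omega(x)/x$. The right side is nonincreasing, so $B\le C_2\Omega(X_1)B$. If $X_1$ was also chosen with $C_2\Omega(X_1)\le1/2$, then $B=0$.

*The compactly supported case.* Here $Y_-(0,x)=0$ for $x\ge X$, so Step 1 has no contribution from the initial line. The whole proof then holds with $\sup_{t\ge0}$ in place of $\limsup_{t\to\infty}$. It gives $W=0$ for $x\ge X_1$. ∎

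## 6. The interior

So far we have no pointwise bound on the solution for $x<X$. We obtain one by treating $x$ as the evolution variable. By (7), $r_1:=\sup_tr(t,X_1)$ is finite.

**Lemma 7.** *There are constants $A,\varepsilon_0>0$ such that, for every $\delta>0$, there is $C_\delta\ge1$ with the following property. Let $t_0>Ar_1$ and*
$$\varepsilon=\sup_{|t-t_0|\le Ar_1}|w(t,X_1)| .$$
*If $C_\delta\varepsilon<\varepsilon_0$, then $|w(t_0,x)|\le C_\delta\varepsilon$ whenever $x\le X_1$ and $r(t_0,x)\ge\delta$.*

*Proof.* We have $r_x=bJ$ and $\partial_\pm r=b(J+\Lambda_\pm u)$. Put $f=\log r+\int_0^x|S'|\,ds$. By (8), there are constants $\varepsilon_0,A,C_3$, independent of $\delta$, such that wherever $|w|\le\varepsilon_0$,

$$
\partial_\pm r\ge\tfrac12r_x>0,\qquad |\partial_\pm t|<A\,\partial_\pm r,\qquad |\partial_\pm w_\pm|\le C_3|w|\,\partial_\pm f. \tag{23}
$$

Consider the compact sets
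$$K=\{(t,x):\ x\le X_1,\ \ r\ge\delta,\ \ |t-t_0|\le Ar\},\qquad K(x_*)=K\cap\{x\ge x_*\}.$$
On $K$, the function $f$ is bounded in terms of $\delta$, independently of $t_0$.

Suppose first that $|w|\le\varepsilon_0$ on $K(x_*)$. From a point $P\in K(x_*)$, follow either characteristic in the direction of increasing $x$. By (23), the functions $r$, $Ar+(t-t_0)$ and $Ar-(t-t_0)$ increase strictly along it. So it stays in $K(x_*)$ until it reaches $x=X_1$.

Let $\mathcal M=\max_{K(x_*)}|w|e^{2C_3f}$. Integrating the last inequality in (23) gives
$$|w_\pm(P)|\le\varepsilon+\tfrac12\mathcal M\,e^{-2C_3f(P)} .$$
Hence $\mathcal M\le2\varepsilon\max_Ke^{2C_3f}$, and so

$$
|w|\le C_\delta\,\varepsilon\quad\text{on }K(x_*). \tag{24}
$$

Now assume $C_\delta\varepsilon<\varepsilon_0$, and suppose that $|w|\ge\varepsilon_0$ somewhere in $K$. Let $x_*$ be the largest label of such a point. Then $x_*<X_1$. Increasing $x$ at fixed $t$ keeps a point in $K$, so continuity gives $|w|\le\varepsilon_0$ on $K(x_*)$. Then (24) contradicts the choice of $x_*$.

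Thus $|w|<\varepsilon_0$ on $K$, and (24) holds on all of $K$. ∎

By Proposition 6 and Lemma 7, for every $\delta>0$,

$$
(q,u)\to0\ \text{ as }t\to\infty,\quad\text{uniformly on }\{x\le X_1,\ r\ge\delta\}. \tag{25}
$$

Energy could still concentrate at the centre in infinite time. Excluding this is the only use of (A3).

**Lemma 8.** *If (A3) holds, then $\mathcal E(t,X_1)\to0$ as $t\to\infty$.*

*Proof.* Define $\mathcal I(t)=\int_0^{X_1}rL_u\,x^2dx$. It is bounded, by (5), (6) and $r\le r_1$. By (4) and integration by parts,

$$
\mathcal I'(t)=\int_0^{X_1}(uL_u+3qJ)\,x^2dx-(r^3q)(t,X_1). \tag{26}
$$

The boundary term tends to zero by Proposition 6.

Write $\bar h=h(\bar p,S)$. The definitions give
$$\eta=uL_u-qJ+JN(G-\bar h).$$
The quantity $N(G-\bar h)$ equals $n(h-\bar h)-nu^2/2$ in the Newtonian case and $nh-n\Gamma\bar h$ in the relativistic case. In both cases it is at most $n(h-\bar h)$, which is at most $C(1+p)$ by (A3). Since $uL_u\ge0$ and $p=\bar p+q>0$, it follows that

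$$
\eta\le C_4\,(uL_u+3qJ)+C_5J. \tag{27}
$$

On $\{r\le\delta\}$ we use (27) and $\int_{\{r\le\delta\}}Jx^2dx=\delta^3/3$. On the rest of $[0,X_1]$, both $\eta$ and $uL_u+3qJ$ tend to zero uniformly, by (25). Since $\delta$ is arbitrary, (26) yields
$$\limsup_{t\to\infty}\big(\mathcal E(t,X_1)-C_4\,\mathcal I'(t)\big)\le0 .$$

By (5) and Proposition 6, $\partial_t\mathcal E(t,X_1)\to0$. Averaging over $[t,t+\Delta]$ therefore gives
$$\limsup_{t\to\infty}\mathcal E(t,X_1)\le\frac{2C_4\sup|\mathcal I|}{\Delta}.$$
Let $\Delta\to\infty$. ∎

## 7. Proof of Theorem 1

**The compactly supported case.** By Proposition 6, $w(t,x)=0$ for all $t$ and all $x\ge X_1$. Fix $t_0>Ar_1$ and apply Lemma 7 with $\varepsilon=0$ and arbitrary $\delta$. This gives $w(t_0,\cdot)\equiv0$. By (5), $E=0$.

**The general case, under (A3).** We compute the energy flux through incoming characteristics. Let $\alpha_S=L_{qq}(0,0,S)$ and $\beta_S=L_{uu}(0,0,S)$. For small $|w|$, uniformly in $S$,
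$$\eta=\tfrac12(\alpha_Sq^2+\beta_Su^2)+O(|w|^3),\qquad \Lambda_-=-\sqrt{\alpha_S\beta_S}+O(|w|),$$
and $w_+=u+\sqrt{\alpha_S/\beta_S}\,q+O(|w|^2)$. So by (5), on $Q$,

$$
\partial_-\mathcal E=x^2(\eta-\Lambda_-qu)=\tfrac12\beta_SW_+^2+O\big(|W|^3/x\big). \tag{28}
$$

Since $E<\infty$, we have $W_-(0,\cdot)\in L^2(X,\infty)$. So there are points $x_j\to\infty$ with $|W_-(0,x_j)|\le x_j^{-1/2}$. Let $t=\sigma_j(x)$, $X_1\le x\le x_j$, be the incoming characteristic from $(0,x_j)$. Then

$$
\mathcal E(0,x_j)=\mathcal E(\sigma_j(X_1),X_1)+\int_{X_1}^{x_j}(\partial_-\mathcal E)(\sigma_j(x),x)\,dx. \tag{29}
$$

On these characteristics, (15) and Proposition 4 give $|W|\le(1+C_0)x^{-1/2}$. By (28) and Proposition 5, the integrand in (29) is bounded in absolute value by
$$C\big(\mathcal H(x)^2+x^{-5/2}\big).$$
This function is integrable and does not depend on $j$.

For fixed $x\ge X_1$ we have $\sigma_j(x)\ge\frac\nu2(x_j-x)\to\infty$. So the integrand tends to zero pointwise, by Proposition 6. By dominated convergence, the integral in (29) tends to zero. The first term on the right of (29) tends to zero by Lemma 8. The left side tends to $E$. Hence $E=0$.

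In both cases, (5) now gives $\eta\equiv0$. Thus $v\equiv0$ and $p\equiv\bar p$. ∎
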